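# Steiner Tree is polynomial when the terminals exclude a planar minor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Protopapas, Thilikos and Wiederrecht conjectured that, assuming P ≠ NP, Steiner Tree is solvable in polynomial time on a rooted-minor-closed class exactly when the terminal sets have bounded bidimensionality. We prove this conjecture with an $n^{\mathrm{poly}(k)}$-time algorithm for bidimensionality at most $k$. The same dichotomy holds for Directed Steiner Tree, Strongly Connected Steiner Subgraph, and directed and undirected Subset TSP. The main step is an ordering theorem: terminals of bounded bidimensionality can be joined by one new path that increases the treewidth of every subgraph by only a bounded factor. This extends the non-crossing order that Naves and Shepherd found for terminals excluding $K_{2,3}$, and it characterizes bounded bidimensionality.

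## 1. Introduction

An *annotated graph* $(G,R)$ is a graph with a set $R\subseteq V(G)$ of terminals. An annotated graph $(G',R')$ is a *rooted minor* of $(G,R)$ if $G$ has a minor model of $G'$ in which the branch set of every vertex of $R'$ meets $R$. A minor model is *$R$-rooted* if all its branch sets meet $R$.

Let $\Gamma_m$ be the $m\times m$ grid. The *bidimensionality* $\operatorname{bd}(G,R)$ is the largest $m$ such that $G$ has an $R$-rooted model of $\Gamma_m$ [TW]. Every planar graph is a minor of a grid. Hence a class closed under rooted minors has bounded bidimensionality if and only if it omits some planar annotated graph. Such a class may still contain arbitrarily large cliques.

### Previous results

Steiner Tree is NP-hard on planar graphs [GJ]. It is known to be polynomial under each of the following restrictions.

- The number of terminals is bounded (Dreyfus and Wagner [DW]).
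- The graph is planar and the terminals lie on a bounded number $\ell$ of faces (Erickson, Monma and Veinott [EMV]). Kisfaludi-Bak, Nederlof and van Leeuwen [KNL] improved the time to $2^{O(\ell)}n^{O(\sqrt\ell)}$.
- The graph is planar and the terminals lie in boundedly many outer layers (Bern and Bienstock [BB]).
- There is no $R$-rooted $K_4$ (Groenland, Nederlof and Koana [GNK]).
- The terminals have bounded torso treewidth (Jansen and Swennenhuis [JS]).

All these are cases of bounded bidimensionality. Protopapas, Thilikos and Wiederrecht [PTW, §7.3] conjectured that bounded bidimensionality is the exact boundary of tractability. Gorsky, Protopapas and Wiederrecht [GPW, §1.2] ask for an $f(k)n^{g(k)}$-time algorithm for bidimensionality $k$.

Recently, Bentert, Cavallaro and Wiederrecht [BCW] proved the analogous dichotomy for a different problem, deciding whether some cycle contains all terminals. Their algorithm takes time $n^{2^{\mathrm{poly}(k)}}$. It deletes vertices that are irrelevant to the existence of a solution and does not address costs.

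### New results

We consider the following problems, with nonnegative rational costs.

- **Steiner Tree:** find a cheapest tree containing $R$. Both edges and vertices may have costs.
- **Directed Steiner Tree:** given $\rho\in R$, find a cheapest arc set containing a path from $\rho$ to every terminal.
- **Strongly Connected Steiner Subgraph:** find a cheapest arc set in which all terminals are mutually reachable.
- **Subset TSP,** directed or undirected: find a cheapest closed walk visiting all terminals.

For a digraph, minors and treewidth refer to its underlying simple graph $G$. Throughout, $n=|V(G)|$.

**Theorem 1.** Given an instance and an integer $k\ge\operatorname{bd}(G,R)$, each of these problems can be solved deterministically in time $n^{\mathrm{poly}(k)}$ times a polynomial in the input length.

**Theorem 2.** Let $\mathcal C$ be a class of annotated graphs closed under rooted minors. If $\mathcal C$ has bounded bidimensionality, each of these problems is polynomial on $\mathcal C$. Otherwise each is NP-hard on $\mathcal C$.

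For Steiner Tree, these theorems prove the conjecture of [PTW] and answer the question of [GPW]. The hardness half of Theorem 2 follows directly from classical results. The algorithms rest on the next theorem.

Write $\tau(H)=\operatorname{tw}(H)+1$, with $\tau=0$ for the graph with no vertices. A *terminal path* is a path with vertex set exactly $R$. Its edges need not belong to $G$, so it is simply a linear order of the terminals.

**Theorem 3 (ordering theorem).** There is a polynomial $\kappa$ such that the following hold whenever $R\neq\emptyset$.

1. Given $k\ge\operatorname{bd}(G,R)$, one can compute in time $2^{\mathrm{poly}(k)}n^{O(1)}$ a terminal path $P$ such that
$$\tau(H\cup P)\le\kappa(k)\,\tau(H)\qquad\text{for every nonempty subgraph }H\subseteq G .$$
2. If $\operatorname{bd}(G,R)=m\ge2$, then for every terminal path $P$ some tree $F\subseteq G$ has $\tau(F\cup P)=\Omega(m/\log m)$.

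### Approach

Our starting point is the work of Naves and Shepherd [NS] on Gomory–Hu trees. They consider a 2-connected graph with at least five terminals and no rooted $K_{2,3}$. They show that its terminals have a cyclic order in which no two disjoint paths cross. After terminal-free pieces are replaced by stars, the graph is planar with all terminals on one face. In particular, every cut with connected sides splits the terminals into two intervals. Thus an excluded terminal minor produces one order that controls all such cuts at once.

Theorem 3 extends this idea to every excluded planar pattern. The order need no longer follow a cycle of $G$, and a treewidth bound replaces the non-crossing condition. Since $P$ does not depend on $H$, the theorem applies to an unknown optimal solution. That solution can then be cut recursively along small separators, each of which splits the terminals into few intervals of $P$.

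Taking separators in the union of an unknown solution and a known graph is an idea used by Klein and Marx [KM] and in [KNL]. Our dynamic program is a version of the send-and-split recursion of [DW, EMV]. Feldmann and Marx [FM] gave a related dynamic program for solutions of bounded treewidth with few terminals.

## 2. Preliminaries

We use the following standard facts about tree-decompositions.

- The parameter $\tau$ is minor-monotone, and $\tau(\Gamma_m)\ge m$.
- The bags meeting a connected vertex set form a subtree.
- Every clique lies in a bag. Hence a graph obtained by gluing graphs along cliques has $\tau$ at most the maximum over the pieces.
- Every nonempty graph $H$ has a vertex of degree less than $\tau(H)$.

We also use two grid theorems. A graph with no $\Gamma_m$ minor has treewidth at most $\mathrm{poly}(m)$ [CC]. If it also has Euler genus at most $g$, its treewidth is $O((g+1)m)$ [DFHT].

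### The structure theorem

An *$a$-near embedding* of a graph $L$ consists of an *apex set* $A$ with $|A|\le a$ and a decomposition $L-A=L_0\cup L_1\cup\dots\cup L_\ell$ with $\ell\le a$, satisfying the following conditions.

- $L_0$ is drawn without crossings in a surface of Euler genus at most $a$.
- The *vortices* $L_1,\dots,L_\ell$ are pairwise vertex-disjoint.
- There are disjoint closed discs $\Delta_1,\dots,\Delta_\ell$ in the surface. The disc $\Delta_i$ meets the drawing exactly in $V(L_0)\cap V(L_i)$, and these vertices lie on its boundary.
- If these vertices are $u_1,\dots,u_h$ in boundary order, then $L_i$ has a path-decomposition $(B_1,\dots,B_h)$ of width at most $a$ with $u_j\in B_j$ for all $j$.

We call $X=A\cup V(L_1)\cup\dots\cup V(L_\ell)$ the *exceptional set*.

Let $(T,\beta)$ be a tree-decomposition of $G$. Its *adhesion* is the maximum of $|\beta(t)\cap\beta(t')|$ over the edges $tt'$ of $T$. The *torso* $G_t$ is obtained from $G[\beta(t)]$ by making $\beta(t)\cap\beta(t')$ a clique for every neighbour $t'$ of $t$.

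The set $R_t$ of *torso terminals* contains $R\cap\beta(t)$. It also contains $\beta(t)\cap\beta(t')$ for each neighbour $t'$ such that some bag on the $t'$-side of the edge $tt'$ has a terminal outside $\beta(t)$.

**Theorem S** ([PTW]; polynomial bounds from [GPW]). There is a polynomial $a=a(k)$ such that every $(G,R)$ with $\operatorname{bd}(G,R)\le k$ has a tree-decomposition $(T,\beta)$ of adhesion at most $a$ in which every node $t$ satisfies one of the following.

- (a) The node $t$ is a leaf with neighbour $t'$, and $\beta(t)\setminus\beta(t')$ contains no terminal.
- (b) The torso $G_t$ has an $a$-near embedding whose exceptional set contains $R_t$.

This structure can be computed in time $2^{\mathrm{poly}(k)}n^{O(1)}$.

With $a=2^{\mathrm{poly}(k)}$, this is the one-colour case of the rainbow-grid theorem of [PTW], whose formulation in terms of $R_t$ we follow. The paper [GPW] obtains that decomposition with polynomial parameters; its introductory statement, Theorem 1.1, writes $\beta(t)\cap R$ in condition (b). Our proofs work for any function $a$. With the bounds of [PTW], $\mathrm{poly}(k)$ becomes $2^{\mathrm{poly}(k)}$ in Theorems 1 and 3, and Theorem 2 is unchanged.

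### Two elementary lemmas

Two vertex sets *touch* if they intersect or are joined by an edge.

**Lemma 4 (substitution).** Let $J,J'$ be graphs. Assign to each $v\in V(J')$ a nonempty connected set $\varphi(v)\subseteq V(J)$. Suppose that $\varphi(u)$ and $\varphi(v)$ touch whenever $uv\in E(J')$, and that every vertex of $J$ lies in at most $c$ of the sets. Then $\tau(J')\le c\,\tau(J)$.

*Proof.* In an optimal tree-decomposition of $J$, replace each bag $B$ by $\{v:\varphi(v)\cap B\ne\emptyset\}$. The bags containing $v$ form a subtree because $\varphi(v)$ is connected. Two touching sets meet a common bag, so every edge of $J'$ is covered. Bag sizes grow by a factor of at most $c$. ∎

The case $g=0$, $\ell=1$ of the next lemma is the $K_{2,3}$ obstruction of [NS]. See [BM] for the relation between rooted $K_{2,s}$ minors and face covers.

**Lemma 5.** Let $J$ be drawn without crossings in a surface of Euler genus at most $g$, and let $U\subseteq V(J)$ be covered by $\ell$ faces. Then $J$ has no $U$-rooted $K_{2,s}$ with $s>\ell(2g+2)$. Consequently,
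$$\operatorname{bd}(J,U)\le 2+2\sqrt{\ell(g+1)} .$$

*Proof.* Suppose there is such a model. Among the $s$ branch sets on one side, some $2g+3$ have a vertex on a common face. Put a new vertex in that face and join it to these vertices. This gives a $K_{3,2g+3}$ minor in the surface. That graph has $2g+6$ vertices and $6g+9$ edges. Euler's formula allows a simple bipartite graph on these vertices only $2((2g+6)-2+g)=6g+8$ edges, a contradiction.

For $m\ge3$, the grid $\Gamma_m$ has a $K_{2,s}$ minor with
$$s=(m-2)\lfloor (m-1)/2\rfloor\ge (m-2)^2/2 .$$
One hub is the first column together with the interior vertices of rows $1,5,9,\dots$. The other is the last column together with the interior vertices of rows $3,7,11,\dots$. The remaining branch sets are the individual interior vertices of the even rows of index less than $m$. So a $U$-rooted $\Gamma_m$ forces $(m-2)^2\le4\ell(g+1)$. ∎

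## 3. Constructing the order

We first order the exceptional vertices of one torso, then the cliques along which other parts attach, and finally all terminals.

### 3.1 Ordering the exceptional set

**Lemma 6.** For each integer $a\ge1$ there is a positive integer $\lambda=O(a^3)$ with the following property. Given an $a$-near embedding of $L$ with nonempty exceptional set $X$, one can compute in polynomial time a path $Q$ with vertex set $X$ such that
$$\tau(J\cup Q)\le\lambda\,(\tau(J-X)+1)\qquad\text{for every subgraph }J\subseteq L .$$

*Proof.* For a vertex $v$ of a vortex, let $\operatorname{first}(v)$ be the index of the first bag of that vortex containing $v$. Let $Q_i$ list $V(L_i)$ in nondecreasing order of $\operatorname{first}$. Let $Q$ list $A$ in any order, followed by $Q_1,\dots,Q_\ell$.

Fix $J$ and put $p=\tau(J-X)$. Let $U=X\cap V(L_0)$. Define a graph $J_0$ on $(V(J)\setminus X)\cup U$. Its edges are the edges of $J$ that lie in $L_0$, together with the boundary path $u_1u_2\cdots u_h$ of each vortex.

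Draw these paths along the disc boundaries. Then $J_0$ is embedded in the surface, and $U$ is covered by at most $a$ faces. Lemma 5 gives $\operatorname{bd}(J_0,U)<2a+3$.

We claim that $J_0$ has no grid minor of side $(2a+3)(p+1)$. Otherwise, divide the grid into $(2a+3)^2$ square blocks of side $p+1$. Since $J_0-U\subseteq J-X$ has no $\Gamma_{p+1}$ minor, some branch set in each block meets $U$. Merging the branch sets of each block gives a $U$-rooted $\Gamma_{2a+3}$, a contradiction. The grid theorem for surfaces now gives
$$\tau(J_0)=O(a^2(p+1)).$$

Next we restore the vortices, by the standard argument (see [Gr]). Apply Lemma 4 to $J_0$ and $J'=(J-A)\cup Q_1\cup\dots\cup Q_\ell$. For $v\in V(J)\setminus X$, put $\varphi(v)=\{v\}$. For $v\in V(L_i)$ with successor $v^+$ on $Q_i$, put
$$\varphi(v)=\{u_j:v\in B_j\}\ \cup\ \{u_j:\operatorname{first}(v)\le j<\operatorname{first}(v^+)\}.$$
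Omit the second set if $v$ is last on $Q_i$.

Each of these sets is a subpath of the boundary path. The half-open index ranges are disjoint, so each $u_j$ lies in at most $|B_j|+1\le a+2$ sets. The sets assigned to adjacent vertices touch:

- for edges of $L_0$, because $v\in\varphi(v)$ for all $v\in V(J_0)$;
- for edges of a vortex, because their ends share a bag;
- for edges $vv^+$, because $\varphi(v^+)$ contains $u_j$ with $j=\operatorname{first}(v^+)$, while $\varphi(v)$ contains $u_j$ or $u_{j-1}$.

Thus $\tau(J')\le(a+2)\tau(J_0)$. Finally, add $A$ and the last vertex of each $Q_i$ to every bag. This covers all remaining vertices and edges of $J\cup Q$. Hence
$$\tau(J\cup Q)\le(a+2)\tau(J_0)+2a=O(a^3(p+1)).\qquad∎$$

### 3.2 Ordering attachment cliques

Arbitrarily many parts of the decomposition may attach at the same vertex. The next lemma orders them with a bound that does not depend on their number.

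**Lemma 7.** Let $L,X,\lambda$ be as in Lemma 6. Let $S_1,\dots,S_m$, with $m\geq1$, be nonempty cliques of $L[X]$; repetitions are allowed. In polynomial time one can reorder this list so that the following holds.

For a subgraph $J\subseteq L$, obtain $J^+$ from $J\cup L[X]$ by adding new vertices $q_0,\dots,q_m$ and making $S_j\cup\{q_{j-1},q_j\}$ a clique for each $j$. Then, for every $J$,
$$\tau(J^+)\le\lambda(\lambda+2)(\tau(J-X)+1)+2 .$$

*Proof.* Let $Q$ be the path from Lemma 6. Applying that lemma to the subgraph $L[X]$ gives $\tau(L[X])\le\lambda$.

Repeatedly delete a vertex of minimum degree from $L[X]$. Let $D(x)$ consist of $x$ and its neighbours at the moment when $x$ is deleted. Then $|D(x)|\le\lambda$. The *anchor* of a clique is its first deleted vertex. A clique with anchor $x$ is contained in $D(x)$.

Order the cliques by the positions of their anchors on $Q$, breaking ties arbitrarily. Let $x_1,\dots,x_r$ be the distinct anchors in order. Choose $0=j_0<j_1<\dots<j_r=m$ so that $S_j$ has anchor $x_i$ exactly when $j_{i-1}<j\le j_i$.

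Fix $J$. We may assume that $L[X]\subseteq J$, since adding $L[X]$ changes neither $J^+$ nor $J-X$. Obtain $J'$ from $J$ by adding only the vertices $q_{j_0},\dots,q_{j_r}$ and making each set
$$C_i=D(x_i)\cup\{q_{j_{i-1}},q_{j_i}\}$$
a clique. Assign connected sets of $J\cup Q$ to the vertices of $J'$ as follows:

- $\varphi(v)=\{v\}$ for $v\in V(J)\setminus X$;
- $\varphi(v)=\{x\in X:v\in D(x)\}$ for $v\in X$, a set consisting of $v$ and some of its neighbours;
- $\varphi(q_{j_i})$ is the subpath of $Q$ from $x_i$ to $x_{i+1}$, for $0<i<r$;
- $\varphi(q_0)=\{x_1\}$ and $\varphi(q_m)=\{x_r\}$.

We have $v\in\varphi(v)$ for all $v\in V(J)$, and $x_i\in\varphi(v)$ for all $v\in C_i$. So adjacent vertices of $J'$ receive touching sets. Each $x\in X$ lies in $|D(x)|$ sets of the second kind and in at most two sets of the last two kinds. Lemmas 4 and 6 give
$$\tau(J')\le(\lambda+2)\,\tau(J\cup Q)\le\lambda(\lambda+2)(\tau(J-X)+1).$$

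Take an optimal tree-decomposition of $J'$. For each $i$, attach to a bag containing $C_i$ a path of new bags
$$C_i\cup\{q_{j-1},q_j\},\qquad j=j_{i-1}+1,\dots,j_i .$$
The result is a tree-decomposition of $J^+$ whose bags have size at most $\tau(J')+2$. ∎

### 3.3 Proof of Theorem 3(1)

Take $(T,\beta)$ from Theorem S. If no node satisfies (b), then $T$ has two nodes and $R$ lies in the intersection of their bags. In that case $|R|\le a$, and any terminal path works because we can add $R$ to every bag of a decomposition of $H$.

Otherwise, root $T$ at a node satisfying (b). Add one isolated nonterminal vertex to $G$, to every bag and to every apex set, and increase $a$ by one. Now adjacent bags always intersect.

For a node $t$, let $\sigma(t)$ be the intersection of its bag with its parent's bag, with $\sigma(t)=\emptyset$ at the root. Let $\gamma(t)$ be the union of the bags in the subtree at $t$, and put
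$$Z_t=R\cap(\gamma(t)\setminus\sigma(t)).$$
For the children $t'$ of $t$, the sets $\gamma(t')\setminus\sigma(t')$ partition $\gamma(t)\setminus\beta(t)$. Every edge leaving such a set ends in $\sigma(t')$.

Call $t$ *active* if $Z_t\ne\emptyset$. The root is active, and so is the parent of every other active node. A non-root node satisfying (a) is inactive. Therefore every active node $t$ satisfies (b). Let $X_t\supseteq R_t$ be its exceptional set.

**The order.** An active node $t$ has two kinds of *items*, each with an associated clique:

- each terminal $z\in\beta(t)\setminus\sigma(t)$, with clique $\{z\}$;
- each active child $t'$, with clique $\sigma(t')$.

There is at least one item. All these sets are nonempty cliques of $G_t$ contained in $R_t$. Order the items by Lemma 7.

Working upwards, define an order $\pi_t$ of $Z_t$ by replacing each child item $t'$ with the list $\pi_{t'}$. Let $P$ be the terminal path given by the order at the root. Given the structure of Theorem S, this takes polynomial time.

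**The treewidth bound.** Fix a nonempty subgraph $H\subseteq G$ and put $w=\tau(H)$. By adding isolated vertices, assume $V(H)=V(G)$.

For active $t$, construct a graph $H_t^*$ from $H[\gamma(t)]$ as follows. Add two new vertices $l_t,r_t$. Add the path that starts at $l_t$, runs through $Z_t$ in the order $\pi_t$, and ends at $r_t$. Finally, make $\sigma(t)\cup\{l_t,r_t\}$ a clique. We prove by induction, from the leaves upwards, that
$$\tau(H_t^*)\le W:=\lambda(\lambda+2)(aw+1)+a+4 .\tag{1}$$

Let $\mathcal K$ be the set of components of the graphs $H[\gamma(t')\setminus\sigma(t')]$, over all inactive children $t'$ of $t$. For $K\in\mathcal K$, the neighbourhood $N_H(K)$ lies in the corresponding set $\sigma(t')$. It is therefore a clique of $G_t$ with at most $a$ vertices.

Let $J$ be $H[\beta(t)]$ with each $N_H(K)$ made a clique. Then $J\subseteq G_t$. For $v\in\beta(t)$, let $\varphi(v)$ consist of $v$ and the vertices of all $K\in\mathcal K$ with $v\in N_H(K)$. These sets are connected in $H$, adjacent vertices of $J$ receive touching sets, and each vertex of $H$ lies in at most $a$ of them. Lemma 4 gives $\tau(J)\le aw$.

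Form $J^+$ as in Lemma 7 from the $m$ ordered items of $t$, and make $\sigma(t)\cup\{q_0,q_m\}$ a clique. The last step increases $\tau$ by at most $a+2$, so the resulting graph has $\tau\le W$. Now glue the following graphs to it along cliques.

- For each $K\in\mathcal K$, take $H[V(K)\cup N_H(K)]$, make $N_H(K)$ a clique, and glue along $N_H(K)$. This graph has $\tau\le w+a\le W$.
- For each active child $t'$, say the $j$th item, take $H_{t'}^*$ and identify $l_{t'}=q_{j-1}$ and $r_{t'}=q_j$. Glue along $\sigma(t')\cup\{q_{j-1},q_j\}$. This graph has $\tau\le W$ by induction.

The glued graph has $\tau\le W$. It contains $H[\gamma(t)]$ and the clique $\sigma(t)\cup\{q_0,q_m\}$. It also contains a path from $q_0$ to $q_m$ that visits $Z_t$ in the order $\pi_t$ and whose only other internal vertices are $q_1,\dots,q_{m-1}$. Contract each of these vertices into the terminal preceding it on the path. The result contains $H_t^*$, with $l_t=q_0$ and $r_t=q_m$. This proves (1).

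At the root, $H\cup P\subseteq H_t^*$. Since $W=O(a^7w)$, we may take $\kappa(k)=O(a(k)^7)$. ∎

## 4. Dynamic programming along the order

A single dynamic program will handle all the problems in Theorem 1.

Let $(V,E)$ be a digraph with underlying graph $G$. It has no loops or parallel arcs, but opposite arcs are allowed. Write $\mathbb N=\{0,1,2,\dots\}$ and fix $d\ge1$. For $f:E\to\mathbb N^d$, let $\partial f(v)\in\mathbb Z^d$ be the inflow minus the outflow at $v$. Given a demand $b:V\to\mathbb Z^d$ that vanishes outside $R$, a *$b$-flow* is a function $f$ with $\partial f=b$.

Each arc has a cost function $c_e:\mathbb N^d\to\mathbb Q_{\ge0}\cup\{\infty\}$, computable in polynomial time, such that
$$c_e(0)=0,\qquad c_e(x+y)\le c_e(x)+c_e(y).$$
The cost of $f$ is $\sum_e c_e(f(e))$. Call $f$ *$(w,M)$-bounded* if its entries are at most $M$ and the underlying graph $H$ of its support has $\tau(H)\le w$.

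**Proposition 8.** Suppose we are given the path $P$ of Theorem 3(1) and positive integers $w,M$, and suppose some $(w,M)$-bounded $b$-flow has finite cost. Then we can find a $b$-flow whose cost is at most that of every $(w,M)$-bounded $b$-flow. The time is $(nM)^{O(d\kappa(k)w)}$ times a polynomial in the input length.

The flow returned need not itself be $(w,M)$-bounded.

*Proof.* If $b=0$, return the zero flow. Otherwise put $s=\kappa(k)w$. Call $\delta:V\to\mathbb Z^d$ *simple* if there is a set $Y\subseteq V$ with $|Y|\le s$ such that:

1. all entries of $\delta$ on $Y$ have absolute value at most $nM$;
2. $\delta$ vanishes outside $R\cup Y$;
3. on each component of $P-Y$, either $\delta=0$ throughout or $\delta=b$ throughout.

The graph $P-Y$ has at most $s+1$ components. Hence there are at most
$$(n+1)^s\,2^{s+1}\,(2nM+1)^{ds}$$
simple vectors, and we can list them. The vector $b$ is simple, with $Y=\emptyset$.

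For simple $\delta$, let $\Phi(1,\delta)$ be the least cost of a function $f$ with $\partial f=\delta$ that is supported on at most one arc and has entries at most $M$. For $2\le j\le|E|$, let
$$\Phi(j,\delta)=\min\{\Phi(i,\delta')+\Phi(j-i,\delta''):\ 1\le i<j,\ \ \delta',\delta''\text{ simple},\ \ \delta'+\delta''=\delta\}.$$
An empty minimum is $\infty$. The table can be filled in the stated time.

Choose $j$ minimizing $\Phi(j,b)$. Unfolding the recursion gives $j$ single-arc functions, and we return their sum. This sum is a $b$-flow. By subadditivity its cost is at most $\Phi(j,b)$, even if an arc occurs more than once.

It remains to compare this value with the cost of a $(w,M)$-bounded $b$-flow $f$. Let $F$ be the support of $f$, with underlying graph $H$. By Theorem 3(1), $H\cup P$ has a tree-decomposition with bags of size at most $s$. By duplicating bags, we may assume that it is rooted, that every node has at most two children, and that the arcs of $F$ are assigned to distinct leaves whose bags contain their ends.

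For a node $t$, let $F_t$ be the set of arcs assigned within its subtree. Let $f_t$ agree with $f$ on $F_t$ and vanish elsewhere.

We claim that $\partial f_t$ is simple. Let $Y$ be the bag at $t$. Let $I$ be the set of vertices outside $Y$ that occur in the subtree at $t$, and put $O=V\setminus(I\cup Y)$.

Every arc of $F$ incident with $I$ belongs to $F_t$, so $\partial f_t=b$ on $I$. No arc of $F_t$ is incident with $O$, so $\partial f_t=0$ on $O$. This gives condition 2. No edge of $P$ joins $I$ to $O$, which gives condition 3. Condition 1 holds because each vertex has fewer than $n$ incoming and fewer than $n$ outgoing arcs.

The arc sets of two sibling nodes are disjoint, so their costs add. Induction up the tree therefore gives
$$\Phi(|F_t|,\partial f_t)\le\operatorname{cost}(f_t)\qquad\text{whenever }F_t\ne\emptyset .$$
At the root, this says $\Phi(|F|,b)\le\operatorname{cost}(f)$. ∎

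## 5. Proofs of Theorems 1 and 2

Steiner trees have treewidth one. For the other problems, we need to show that some optimal solution has small treewidth.

Call a subgraph $H\subseteq G$ *lean* if it is connected, contains $R$, and has no cycle $C$ such that $R$ lies in a single component of $H-V(C)$.

**Lemma 9.** There is a polynomial $w_0$ such that, if $\operatorname{bd}(G,R)\le k$, then every lean subgraph $H$ has $\tau(H)\le w_0(k)$.

*Proof.* By [CC], it suffices to show that $H$ has no $\Gamma_{4(k+1)}$ minor. Suppose it has one. Since $H$ is connected, we can enlarge the branch sets so that they partition $V(H)$.

Divide the grid into $(k+1)^2$ blocks of size $4\times4$. If every block contained a terminal, merging each block would give an $R$-rooted $\Gamma_{k+1}$. So some block contains no terminal.

The four central branch sets of that block together contain a cycle $C$. Deleting the four corresponding grid vertices leaves the grid connected. Hence the union of all other branch sets is connected, contains $R$, and avoids $C$. This contradicts leanness. ∎

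### Proof of Theorem 1

Assume that $|R|\ge2$ and that the instance is feasible; the other cases are easily recognized and solved. Let $p_e$ be the cost of arc $e$. Fix $\rho\in R$, taking the given root for Directed Steiner Tree. Define
$$b_0(\rho)=1-|R|,\qquad b_0(z)=1\ \ (z\in R\setminus\{\rho\}),\qquad b_0(v)=0\ \ (v\notin R).$$
By flow decomposition, an arc set supports a $b_0$-flow if and only if it contains a path from $\rho$ to each terminal. In that case it supports one with entries at most $n$. The same holds for $-b_0$ and paths to $\rho$.

We apply Proposition 8 with $M=n$ in every case.

**Directed Steiner Tree.** Take $d=1$, $b=b_0$, and $c_e(x)=p_e$ for $x\ne0$. The support of any $b$-flow is a feasible solution of the same cost. Some optimal solution is an arborescence, and it supports a $(2,n)$-bounded $b$-flow. So Proposition 8 with $w=2$ yields an optimum.

**Steiner Tree.** Replace each edge by two opposite arcs. Give the arc $(u,v)$ the cost of the edge $uv$ plus the cost of the vertex $v$. Trees containing $R$ correspond to arborescences rooted at $\rho$ that contain $R$. Their costs differ by the fixed cost of $\rho$, so the previous case applies.

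For the last two problems we use two observations.

- In the support of a nonnegative circulation, every arc lies on a directed cycle. Hence every weak component of the support is strongly connected.
- Let $C$ be a cycle in the underlying graph of an arc set $F$. Choose one arc of $F$ for each edge of $C$, and give it the value $+1$ or $-1$ according to its direction around $C$. This defines a nonzero vector $\chi_C\in\{0,\pm1\}^E$ with $\partial\chi_C=0$.

**Strongly Connected Steiner Subgraph.** Take $d=2$, $b=(b_0,-b_0)$, and $c_e(x)=p_e$ for $x\ne(0,0)$. An arc set is feasible exactly when it supports a $b$-flow.

Let $F$ be an inclusion-minimal optimal solution, with underlying graph $H$. By minimality, $F$ is strongly connected. We show that $H$ is lean.

Suppose that $R$ lies in one component of $H-V(C)$ for some cycle $C$. Summing directed cycles gives a nonnegative circulation $y$ with support exactly $F$. Choose the sign of $\chi_C$ so that it has a negative entry, and take the largest $\varepsilon$ with $y+\varepsilon\chi_C\ge0$.

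The support $F'$ of this circulation is a proper subset of $F$. It contains every arc of $F$ with no end on $C$. So $R$ lies in one weak component of $F'$, and hence in one strong component. This contradicts the minimality of $F$.

By Lemma 9, $F$ supports a $(w_0(k),n)$-bounded $b$-flow. Proposition 8 therefore yields an optimum.

**Subset TSP.** The undirected problem reduces to the directed one by replacing each edge with two opposite arcs.

Call $y\in\mathbb N^E$ a *tour vector* if it is a circulation and $R$ lies in one weak component of its support. Every closed walk through $R$ gives a tour vector of the same cost. Conversely, an Euler tour of the component containing $R$ turns a tour vector into such a walk of no greater cost.

Take $d=2$, $b=(b_0,0)$, and
$$c_e(x,y)=\begin{cases}\infty&\text{if }x>0\text{ and }y=0,\\ p_e\,y&\text{otherwise.}\end{cases}$$
This function is subadditive, because the pairs of finite cost are closed under addition and the cost is additive on them. If $(x,y)$ is a $b$-flow of finite cost, then the support of $y$ contains that of $x$. So $y$ is a tour vector with the same cost.

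Number the arcs $e_1,e_2,\dots$, and choose the tour vector $y$ that lexicographically minimizes
$$\Big(\sum_e p_ey_e,\ \sum_e y_e,\ y_{e_1},\ y_{e_2},\ \dots\Big).\tag{2}$$
The underlying graph $H$ of its support is connected, since other components could be discarded.

Cut an Euler tour of $y$ at one visit to each terminal. Each of the $|R|$ resulting walks is a path, since otherwise it could be shortened. Thus $y_e\le n$ for all $e$.

Suppose that $R$ lies in one component of $H-V(C)$ for some cycle $C$. Then both $y+\chi_C$ and $y-\chi_C$ are tour vectors. The map (2) is linear and injective, so one of them has a lexicographically smaller value than $y$. This contradiction shows that $H$ is lean.

The support of $y$ is strongly connected, so it supports a $b_0$-flow $x$ with entries at most $n$. By Lemma 9, $(x,y)$ is a $(w_0(k),n)$-bounded $b$-flow of optimal cost. Proposition 8 yields an optimal tour vector. Its entries are at most $n|E|$, so an Euler tour can be written down in polynomial time.

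In all cases $d\le2$, $M=n$, and $w$ is polynomial in $k$. This gives the stated running time. ∎

### Proof of Theorem 2

If $\mathcal C$ has bounded bidimensionality, apply Theorem 1. Otherwise $\mathcal C$ contains every planar annotated graph.

Steiner Tree is NP-hard on planar graphs [GJ]. Replacing edges by opposite arcs gives the same for Directed Steiner Tree.

For the other problems, take a planar graph on $n\ge3$ vertices, with unit costs and $R=V(G)$. Replace edges by opposite arcs for the directed problems. There is a solution of cost at most $n$ if and only if the graph has a Hamiltonian cycle. Deciding this is NP-complete [GJT]. ∎

## 6. Lower bounds

### Proof of Theorem 3(2)

Fix a terminal path $P$ and an $R$-rooted model of $\Gamma_m$. In each branch set, choose a spanning tree and a representative terminal. For each grid edge, choose an edge of $G$ joining the corresponding branch sets.

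Let every grid vertex except the top-left corner select, independently and uniformly, one of its at most two edges leading up or left. The selected edges form a spanning tree of the grid. Together with the trees inside the branch sets, they give a random tree $F\subseteq G$.

Suppose that $\tau(F\cup P)\le s$ for every outcome. We may assume $s\le m/12$, since otherwise we are done.

By the standard balanced separator property of treewidth, each outcome has a set $Y$ of at most $s$ vertices with the following property. The graph $(F\cup P)-Y$ splits into two sides with no edges between them, each containing at most $2m^2/3$ representatives.

Colour a grid vertex grey if its branch set meets $Y$. Otherwise colour it $1$ or $2$, according to the side containing its branch set. This colouring has three properties:

1. At most $s$ vertices are grey.
2. Each of the colours $1$ and $2$ is used at least $m^2/3-s\ge m^2/4$ times.
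3. The sequence of colours of the non-grey representatives along $P$ changes at most $s$ times.

Moreover, no selected grid edge joins colours $1$ and $2$. The number of colourings with properties 1–3 is at most $2(m^2+1)^{2s}$.

Fix one such colouring. We show that at least $m/3$ vertex-disjoint grid edges join colours $1$ and $2$. Call a row or column *clean* if it has no grey vertex.

If all clean rows contain both colours, or all clean columns do, we obtain at least $m-s$ such edges. Otherwise some clean row and some clean column are monochromatic. They intersect, so they have the same colour, say $1$. By property 2, colour $2$ meets at least $m/2$ rows or at least $m/2$ columns. Each of these parallel lines also meets colour $1$, and at least $m/2-s\ge m/3$ of them are clean. Each clean one supplies an edge.

These disjoint edges are selected independently, each with probability at least $1/2$. So the probability that none is selected is at most $2^{-m/3}$. Every outcome has a colouring for which this happens. The union bound gives
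$$1\le 2(m^2+1)^{2s}\,2^{-m/3}.$$
Hence $s=\Omega(m/\log m)$. ∎

### The exponent must grow with $k$

As noted in [GPW], the exponent in Theorem 1 must depend on $k$ under the Exponential Time Hypothesis. Under that hypothesis, [KNL] excludes time $f(\ell)n^{o(\sqrt\ell)}$, for every computable $f$, for planar Steiner Tree with terminals on $\ell$ faces. By Lemma 5, these instances have bidimensionality at most $2+2\sqrt\ell$. So there is no $f(k)n^{o(k)}$-time algorithm. The optimal exponent therefore lies between linear and polynomial in $k$; we do not determine its exact growth.
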